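\documentclass[reqno,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title{Smoothness of optimal transport maps\\ on weak Ma--Trudinger--Wang manifolds}
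\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study optimal maps for the squared distance on an arbitrary compact Riemannian manifold satisfying the weak Ma--Trudinger--Wang condition. We prove that optimal maps between positive Lipschitz densities stay uniformly away from the cut-locus. Consequently they are $C^{1,\alpha}$ diffeomorphisms, and smooth ones if the densities are smooth. Nothing is assumed about the cut-locus, the conjugate points or strictness of the curvature condition. We also show that some regularity of the densities is needed: there are nearly round spheres, in every dimension, on which an optimal map between densities bounded away from zero and infinity sends a point to a conjugate point. So the theorem of Figalli, Kim and McCann on products of spheres extends to all weak MTW manifolds for Lipschitz densities, but not for bounded ones. The proof starts from the convexity of injectivity domains and the H\"older estimate recently obtained by OpenAI, and rests on a Hardy inequality for the linearized Monge--Amp\`ere operator.
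\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold without boundary, of dimension $n\ge2$, and let $\rho,\bar\rho$ be probability densities on $M$. By McCann's theorem \cite{M}, there is an essentially unique map $T$ which pushes $\rho\vol$ to $\bar\rho\vol$ and minimizes
\[
\int_M c(x,T(x))\,\rho(x)\,d\vol(x),\qquad c=\dist^2/2 .
\]
It has the form $T=\exp\n u$ for a $c$-convex potential $u$. This paper determines the manifolds on which $T$ is smooth whenever the densities are smooth and positive.

The relevant curvature condition was found by Ma, Trudinger and Wang \cite{MTW,TW}. Loeper \cite{L1} showed that its weak form, called (MTW) below, is necessary; see also \cite[Chapter 12]{V}. Where the cost is smooth, (MTW) gives higher regularity of strictly $c$-convex $C^1$ potentials \cite{LTW}. The cost is singular on the cut-locus, however, and the main obstacle to sufficiency is the \emph{stay-away property} $T(x)\notin\Cut(x)$.

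This property has been established one geometry at a time. It is known on the round sphere \cite{DL,L2}, on complex projective space \cite{KM}, on strictly MTW manifolds without conjugate cut points \cite{LV}, and, for smooth densities, on positively curved symmetric spaces and on manifolds with curvature $C^2$-close to a positive constant \cite{DG,D,GY}. Warren \cite{W} treats measures which are close in the Wasserstein distance. Figalli, Kim and McCann \cite{FKM} proved it on products of round spheres, for all densities bounded away from zero and infinity. Smoothness remained open for general non-negatively cross-curved manifolds, where it was conjectured in \cite{KM}, and for the $C^4$ perturbations of the sphere studied in \cite{FR,FRV2}.

The question of continuity was settled recently. Following earlier work in \cite{LV,FRV1,FGR}, two preprints of OpenAI show that (MTW) implies convexity of the injectivity domains \cite{O1} and a uniform H\"older estimate for $T$ and $T^{-1}$ \cite{O2}. They do not assert that $T$ avoids the cut-locus. They leave open the possibility that $x$ and $T(x)$ are conjugate along a unique minimizing geodesic. In that case the coefficients of the Monge--Amp\`ere equation blow up.

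Our main results decide when this happens. On \emph{every} (MTW) manifold, optimal maps between positive Lipschitz densities stay away from the cut-locus, uniformly in the bounds on the densities (Theorem~\ref{T:stay}). Hence (MTW) is necessary and sufficient for all optimal maps between smooth positive densities to be smooth (Corollary~\ref{C:reg}). On the other hand, the statement of \cite{FKM} for bounded densities is false on general (MTW) manifolds, even on metrics arbitrarily close to the round one (Theorem~\ref{T:fail}). We do not decide the intermediate case of continuous or H\"older densities. The proof of Theorem~\ref{T:stay} uses the main theorems of \cite{O1,O2}, which are quoted in Section~\ref{S:not}.

\medskip
\noindent{\bf Organization of the paper.} Section~\ref{S:not} fixes the notation and states the results we quote. Section~\ref{S:pre} describes the cost near conjugate points and the linearized operator. Section~\ref{S:var} derives from (MTW) a second variation estimate which is uniform up to the cut-locus. The main results and a sketch of the argument are in Section~\ref{S:main}. Sections~\ref{S:proof} and~\ref{S:fail} contain the proofs.

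\section{Notation and assumptions}\label{S:not}

We use the metric to identify vectors with covectors, and symmetric maps with quadratic forms. Let $I\subset TM$ be the open set of $\gamma=(x,p)$ such that $t\mapsto\exp_x(tp)$ is minimizing beyond time $1$, and let $I(x)$ be its fiber. The closure $\cl I$ is the compact set of minimizing velocities, and $t\cl I\subset I$ for $0\le t<1$. If $(x,p)\in\p I$, then either $d\exp_x$ is singular at $p$, or there is a second minimizing velocity $p_2$ from $x$ to $\exp_xp$. A \emph{cut direction} at $(x,p)$ is a unit vector $\omega$ in the kernel of $d\exp_x$ at $p$, or of the form $(p_2-p)/|p_2-p|$.

The \emph{reversal} $R(x,p)=(y,q)$ is defined by $y=\exp_xp$ and $q=-\frac d{dt}|_{t=1}\exp_x(tp)$. It is an involution which preserves $I$ and changes the sign of the symplectic form. We fix an $R$-invariant Riemannian metric on $TM$. A bar marks the object obtained by exchanging source and target. A \emph{canonical chart} of $TM\simeq T^*M$ is one induced by a chart of $M$, taken from a fixed finite atlas.

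For $(x,p)\in I$ put $A(x,p)=-\n^2_xc(x,\exp_xp)$. The derivative of such a function in the fiber direction $\eta$ is written $A'[\eta]$.

\begin{assumption}[\bf MTW]\label{A:mtw}
If $\xi\perp\eta$, then $t\mapsto A(x,p+t\eta)(\xi,\xi)$ is convex on every interval on which $p+t\eta\in I(x)$.
\end{assumption}

\begin{assumption}[\bf bounds on the densities]\label{A:dens}
We have $\lambda\le\rho,\bar\rho\le1/\lambda$ for some $\lambda>0$, and $\rho,\bar\rho$ are $L$-Lipschitz.
\end{assumption}

For a continuous function $w$ let $w^c(y)=\max_x\{-c(x,y)-w(x)\}$. The potentials satisfy $\bar u=u^c$ and $u=\bar u^c$, and they are uniformly Lipschitz and semiconvex. We write $y\in\p^cu(x)$ when equality holds in
\begin{equation}\label{E:gap}
u(x)+\bar u(y)+c(x,y)\ge0 .
\end{equation}
We quote three results. All of them assume (MTW).

\begin{theorem}[{\cite[Theorem 1.1]{O1}}]\label{T:O1}
Each $I(x)$ is convex.
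\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{O2}}]\label{T:O2}
If $\lambda\le\rho,\bar\rho\le1/\lambda$, then $T$ has a representative which is a homeomorphism. Both $T$ and $T^{-1}$ are H\"older continuous, with exponent and constant depending only on $M$ and $\lambda$.
\end{theorem}

\begin{theorem}[\cite{LTW}, applied locally as in {\cite[Corollary 5.3]{FKM}}]\label{T:LTW}
Let $\rho,\bar\rho\in C^\alpha$ be positive, $0<\alpha<1$. If $u,\bar u\in C^1$ (so $u$ is strictly $c$-convex) and the graph of $\n u$ lies in $I$, then $u\in C^{2,\alpha}$. If the densities are smooth, so is $u$.
\end{theorem}

We call $u$ a \emph{classical solution} if $\rho,\bar\rho,u$ are smooth, $\gamma(x):=(x,\n u(x))\in I$ for all $x$, the form
\[
W:=\n^2u-A(x,\n u)
\]
is positive definite, and $T=\exp\n u$ is a diffeomorphism pushing $\rho$ to $\bar\rho$. Then $u$ is the optimal potential. Indeed a minimum point $x$ of $u+c(\cdot,y)$ satisfies $T(x)=y$, so it equals $T^{-1}(y)$. Moreover $\bar u$ is a classical solution of the reverse problem.

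Until Section~\ref{S:fail} we assume (MTW). The symbols $C$, $O(\cdot)$, $\lesssim$, $\approx$ involve constants depending only on $M,\lambda,L$.

\section{Preliminary results}\label{S:pre}

\subsection{Splitting a geodesic at its midpoint}

Fix a small $\tau_0>0$ and let $\cN=(1+\tau_0)\cl I$. For $(x,p)\in\cN$ and $0\le\tau\le\tau_0$, put $z=\exp_x(p/2)$, $y_\tau=\exp_x((1-\tau)p)$ and
\begin{equation}\label{E:F}
F_\tau(x',z')=2c(x',z')+\frac{c(z',y_\tau)}{1/2-\tau}\ \ge\ \frac{c(x',y_\tau)}{1-\tau}.
\end{equation}
Equality holds at $(x,z)$ if $(1-\tau)p\in\cl I$. Both halves of the geodesic stay in a compact subset of $I$, so $F_\tau$ is smooth near $(x,z)$, uniformly in all parameters. Define
\[
K=2\n_x^2c(x,z),\qquad P=-2\n_x\n_zc(x,z),\qquad S_\tau=P^{-T}\,\n^2_{z}F_\tau\,P^{-1}.
\]
These are smooth on $\cN$, and $P:T_zM\to T_xM$ is invertible. The Hessian of $F_\tau$ in the direction $(\xi,P^{-1}\zeta)$ is
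\[
E_\tau(p;\xi,\zeta)=K(\xi,\xi)-2\,\xi\cdot\zeta+S_\tau(\zeta,\zeta).
\]
We omit the index $\tau$ when it is $0$. The next lemma is standard; radial shortening is used in the same way in \cite{O1,O2}.

\begin{lemma}\label{L:S}
\begin{itemize}
\item[(1)] $\p_\tau S_\tau\gtrsim{\rm Id}$, and $S_\tau\ge0$ if $(1-\tau)p\in\cl I$.
\item[(2)] $d\exp_x=\bar P^{-T}P^TS$ at $p$.
\item[(3)] If $(1-\tau)p\in I$, then $S_\tau>0$, $S_\tau p=\frac{1-\tau}{1-2\tau}\,p$, and
\[
A_\tau(p):=\frac{A(x,(1-\tau)p)}{1-\tau}=S_\tau^{-1}-K,\qquad A_\tau(\xi,\xi)=-\min_\zeta E_\tau(p;\xi,\zeta).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Along a geodesic $\sigma$ issuing from $z$, we have $\frac d{dt}\big[\n_z^2c(z,\sigma(t))/t\big]=-Y(t)^{-1}Y(t)^{-T}$, where $Y$ is the Jacobi matrix with $Y(0)=0$, $Y'(0)={\rm Id}$. This gives the monotonicity. Nonnegativity follows from \eqref{E:F}. Differentiating the equations for the midpoint gives
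\begin{equation}\label{E:mid}
\dot p+K\dot x=P\dot z,\qquad \dot q+\bar K\dot y=\bar P\dot z,\qquad P^TSP\,\dot z=P^T\dot x+\bar P^T\dot y ,
\end{equation}
and (2) is the case $\dot x=0$. For (3), minimize \eqref{E:F} in $z'$, and use that $\n^2_xc(x,\exp_xp)\,p=p$ on $I$.
\end{proof}

For $\gamma=(x,p)\in\cN$, $y=\exp_xp$ and small $k\in T_xM$, let
\begin{equation}\label{E:G}
G(\gamma,k)=\tfrac14|p+k|^2+2c\big(\exp_x\tfrac{p+k}2,\,y\big)-\tfrac12|p|^2 .
\end{equation}
This smooth function is nonnegative for $\gamma\in\cl I$, and vanishes if $p$ and $p+k$ are both minimizing velocities to $y$. At $k=0$ we have $G=0$, $G_k=0$ and $G_{kk}=S$ for all $\gamma$. Hence, in any of our charts,
\begin{equation}\label{E:Gb}
|G_\gamma|+|G_{\gamma\gamma}|\lesssim|k|^2,\qquad |G_{\gamma k}|\lesssim|k| .
\end{equation}
If $p$ and $p+r\omega$ are minimizing velocities to $y$, with $|\omega|=1$ and $r$ small, then $t\mapsto G(\gamma,t\omega)$ has double zeros at $0$ and $r$. By Rolle's theorem,
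\begin{equation}\label{E:Sr}
S(\omega,\omega)\lesssim r^2 .
\end{equation}

\subsection{H\"older continuity of the velocity}

\begin{lemma}\label{L:hol}
There is $\beta\in(0,1)$ such that every classical solution satisfies $\|\n u\|_{C^\beta}\le C$, with $\beta$ and $C$ independent of $L$. If $\gamma'=(x',p')\in\cl I$ is within distance $\e$ of some $\gamma(x)$, then all minimizing velocities from $x'$ to $\exp_{x'}p'$ are within $C\e^{\beta/2}$ of $p'$.
\end{lemma}

\begin{proof}
By Theorem~\ref{T:O2}, $|\n u|^2=2c(x,T(x))$ is bounded in some $C^\alpha$. Work in a chart, take $|x_1-x_2|=l^2$, and let $p_i=\n u(x_i)$ and $p=(p_1+p_2)/2$. By semiconvexity,
\[
u(x)\ge u(x_1)+p\cdot(x-x_1)-Cl^2-C|x-x_1|^2 .
\]
So a minimum point $x$ of $u-p\cdot x+2C|x-x_1|^2$ has $|x-x_1|+|\n u(x)-p|\lesssim l$. Therefore
\[
\tfrac14|p_1-p_2|^2=\tfrac12\big(|p_1|^2+|p_2|^2\big)-|p|^2\lesssim l^\alpha ,
\]
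and we take $\beta=\alpha/4$.

For the second claim, the left side of \eqref{E:gap} is $O(\e)$ at $(x',\exp_{x'}p')$. If $p_2$ is any minimizing velocity for this pair, semiconcavity of $c$ gives $u(\exp_{x'}k)\ge u(x')+p_2\cdot k-C\e-C|k|^2$. Comparing this with the $C^{1,\beta}$ bound yields $|p_2-\n u(x')|\lesssim\e^{\beta/(1+\beta)}$.
\end{proof}

\subsection{The linearized operator}

Let $u$ be a classical solution, and evaluate $A,K,S$ at $\gamma(x)$. Put
\[
U=(\n^2u+K)^{-1}=(W+S^{-1})^{-1},\qquad H=\tr U^{-1}+\tr\bar U^{-1},
\]
where $\bar U$ is evaluated at $T(x)$. Then $U\le S\le C$, $U\le W^{-1}$, and $\tr W+\tr S^{-1}\le H$. The linearized Monge--Amp\`ere operator (compare \cite{CG,KMW}) is
\[
\cL\psi=\rho^{-1}\dv(\rho\,W^{-1}\n\psi).
\]
We write $\langle\n\psi,\n\chi\rangle_W=W^{-1}(\n\psi,\n\chi)$. All integrals in Sections~\ref{S:pre}--\ref{S:proof} are taken against $\rho\vol$, so $\int\chi\cL\psi=-\int\langle\n\chi,\n\psi\rangle_W$.

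Since $DT=d\exp\cdot W$, we have $W(\dot x,\dot x)=-c_{xy}(\dot x,\dot y)=\bar W(\dot y,\dot y)$ along the graph of $T$. Thus $T$ identifies $\cL$ with $\bar\cL$. Together with Lemma~\ref{L:S}(2) and the Gauss lemma, this also gives
\begin{equation}\label{E:ids}
\tr(S^{-1}W^{-1}S^{-1})\lesssim\tr\bar W\le H,\qquad
\langle\n(\bar u\circ T),\n\psi\rangle_W=-\n u\cdot\n\psi .
\end{equation}
For $e\in T_xM$, let $Z(e)$ be the tangent vector to the graph of $\n u$ with $\dot x=Ue$. In a canonical chart,
\begin{equation}\label{E:Z}
Z(e)=(0,e)+O(|Ue|).
\end{equation}

\begin{lemma}\label{L:op}
\begin{itemize}
\item[(1)] $\cL\psi=W^{-1}:\big(\n^2\psi-A'[\n\psi]\big)+\tr\big(S^{-1}S'[\n\psi]\big)+O(|\n\psi|)$.
\item[(2)] Let $\Phi$ be smooth on $TM$ and $\psi=\Phi\circ\gamma$. Let $e_i$ and $\bar e_i$ be orthonormal bases for $U$ and $\bar U$, and put $Z_i=Z(e_i)$, $\bar Z_i=\bar Z(\bar e_i)$. Then
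\begin{align*}
|\n\psi|_W^2&=\sum d\Phi(Z_i)^2+\sum d\Phi(\bar Z_i)^2\lesssim H\,|d\Phi|^2,\\
\cL\psi&=\sum D^2\Phi(Z_i,Z_i)+\sum\bar D^2\Phi(\bar Z_i,\bar Z_i)+O(|d\Phi|).
\end{align*}
Here $D^2$ and $\bar D^2$ are the Hessians in canonical charts $(x,p)$ and $(y,q)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Replacing $u$ by $u+t\psi$ moves $T$ with velocity $DT\,W^{-1}\n\psi$. So $\cL\psi$ is the derivative at $t=0$ of $\log\big(\bar\rho(T)\det d\exp\,\det W\big)$. Now use Lemma~\ref{L:S}(2).

(2) Parametrize the graph by the midpoint $z$. By \eqref{E:mid}, $\dot x=UP\dot z$ and $\dot y=\bar U\bar P\dot z$. The forms $U_*=P^TUP$ and $\bar U_*=\bar P^T\bar U\bar P$ therefore add up to $S_*=P^TSP$. In these coordinates $W=U_*-U_*S_*^{-1}U_*$, whose inverse is $U_*^{-1}+\bar U_*^{-1}$. So the symbol of $\cL$ is $\cA+\bar\cA$, where $\cA=\sum Z_i\otimes Z_i$ and $\bar\cA=\sum\bar Z_i\otimes\bar Z_i$. This gives the first formula, because $\sum|e_i|^2=\tr U^{-1}$.

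The Hamiltonian field $(\Phi_p,-\Phi_x)$ is the tangent vector to the graph with $\dot x=\Phi_p$, minus $(0,\n\psi)$. Its $y$-component is $-\Phi_q$. Hence $W^{-1}\n\psi=\Phi_p+DT^{-1}\Phi_q$, and
\[
\cL\psi=\rho^{-1}\dv_x(\rho\,\Phi_p)+\bar\rho^{-1}\dv_y(\bar\rho\,\Phi_q)
=\cA_1:D^2\Phi+\bar\cA_1:\bar D^2\Phi+O(|d\Phi|),
\]
where $\cA_1:D^2\Phi=u_{ij}\Phi_{p_ip_j}+\Phi_{p_ix_i}$. The tensor $\cA_1-\cA$ is bounded, because $\sum e_i\otimes e_i=U^{-1}$, $\sum e_i\otimes Ue_i={\rm Id}$ and $\sum Ue_i\otimes Ue_i=U$. Comparing symbols gives $\cA_1-\cA=\bar\cA-\bar\cA_1$. Since $D^2\Phi-\bar D^2\Phi=O(|d\Phi|)$, the second formula follows.
\end{proof}

\section{A second variation estimate}\label{S:var}

For $p,p+\eta\in\cN(x)$, $\zeta,b\in T_xM$ and $\xi=S_\tau(p)\zeta$, define
\[
Q_\tau(\zeta,b)=E_\tau(p+\eta;\xi,\zeta+b)-E_\tau(p;\xi,\zeta)-\p_pE_\tau(p;\xi,\zeta)[\eta].
\]
When $\xi\perp\eta$, (MTW) provides a vector $b$ with $Q_\tau\le0$, but $b$ may be arbitrarily large near conjugate points. The next lemma trades a small error for control of $b$, and also allows a defect of orthogonality.

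\begin{lemma}\label{L:var}
There is $c_1>0$ with the following property. Let $0<\tau\le\tau_0$, and suppose that $(1-\frac\tau2)p$ and $(1-\frac\tau2)(p+\eta)$ lie in $\cl I(x)$. Write $\eta=r\omega$ with $|\omega|=1$. Then for every $\zeta$ there is $b$ such that
\[
Q(\zeta,b)+c_1\tau|b|^2\lesssim r^2\Big(\tau|\zeta|^2+\frac{\delta^2}\tau\Big),
\qquad\text{where }\ \delta=\frac{|S_\tau(p)(\zeta,\omega)|}{\tau+|p\cdot\omega|}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{L:S}, $S_\tau\gtrsim\tau$ and $|S_\tau\omega\cdot p|\ge|p\cdot\omega|$. So $|S_\tau\omega|\gtrsim\tau+|p\cdot\omega|$, and there is $\zeta'=\zeta+O(\delta)$ such that $\xi'=S_\tau\zeta'$ is orthogonal to $\eta$. By Theorem~\ref{T:O1} the segment $(1-\tau)[p,p+\eta]$ lies in $I(x)$. Lemma~\ref{L:S}(3) and (MTW) give
\[
\min_bQ_\tau(\zeta',b)=-\big(A_\tau(p+\eta)-A_\tau(p)-A_\tau'(p)[\eta]\big)(\xi',\xi')\le0 .
\]
Let $b$ be the minimizer. Expanding the definition,
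\[
Q_\tau(\zeta,b)=\mathcal R_\tau(\zeta,\zeta)+2\big(S_\tau(p+\eta)-S_\tau(p)\big)(\zeta,b)+S_\tau(p+\eta)(b,b).
\]
Here $\mathcal R_\tau$ collects second-order Taylor remainders of $K$ and $S_\tau$, so $|\mathcal R_\tau|+|\p_\tau\mathcal R_\tau|\lesssim r^2$. By Lemma~\ref{L:S}(1), for some $c_1>0$,
\[
0\ge Q_\tau(\zeta',b)\ge Q(\zeta,b)+2c_1\tau|b|^2-C(\tau|\zeta|+\delta)\big(r^2(|\zeta|+\delta)+r|b|\big).
\]
Young's inequality concludes the proof.
\end{proof}

The first application concerns the shape of $\p I$. The fiber $I(x)$ is convex. We show that, in a hyperplane of directions, this convexity survives a small tilt out of the fiber.

\begin{lemma}[\bf supporting functions]\label{L:supp}
Let $\gamma'=(x,p)\in\p I$, and suppose that all minimizing velocities from $x$ to $\exp_xp$ are sufficiently close to $p$. Then there are a cut direction $\omega$, a linear form $\ell$ on $T_xM$ with $|\ell|\lesssim1\lesssim\ell(\omega)$, and a smooth function $g(\gamma,k)$ defined near a point $(\gamma',k_0)$, with the following properties in a canonical chart.
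\begin{itemize}
\item[(1)] $g\ge0$ for $\gamma\in\cl I$, and $g(\gamma',k_0)=0$. At $(\gamma',k_0)$ we have
\[
|g_\gamma|+|g_{\gamma\gamma}|+|g_{\gamma k}|\lesssim1\lesssim-g_\gamma(0,p).
\]
\item[(2)] If $\ell(e)=0$, $0<\tau\le\tau_0$ and $|g_\gamma(0,e)|\lesssim\tau|e|$, then there is $\dot k$ such that
\[
D^2g\big[(0,e),\dot k\big]+c_2\tau|\dot k|^2\lesssim\tau|e|^2 .
\]
\end{itemize}
Here $c_2>0$ is uniform, and $D^2g[\,\cdot\,]$ is the second derivative at $(\gamma',k_0)$ in the indicated direction.
\end{lemma}

\begin{proof}
Put $\dot S=\p_\tau S_\tau|_{\tau=0}$.

\emph{Case I: $p$ is conjugate.} Take a unit vector $\omega\in\ker S$, and set $g(\gamma,k)=S(\gamma)(k,k)$, $k_0=\omega$, $\ell=\dot S(\omega,\cdot)$. Lemma~\ref{L:S} gives (1), since $g_\gamma(0,p)=-\dot S(\omega,\omega)$.

If $\ell(e)=0$, then $S_\tau(\omega,e)=O(\tau^2|e|)$. As $S_\tau(\omega,\omega)\gtrsim\tau$, there is $e'=e+O(\tau|e|)$ orthogonal to $\xi=S_\tau\omega$. Note that $|\xi|\lesssim\tau$. Apply (MTW) to $A_\tau(\xi,\xi)$ in the direction $e'$. With primes denoting derivatives along $e'$ and with $\dot k=-S_\tau^{-1}S_\tau'\omega$, it reads
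\[
S_\tau''(\omega,\omega)+4S_\tau'(\omega,\dot k)+2S_\tau(\dot k,\dot k)=-(S_\tau^{-1})''(\xi,\xi)\le-K''(\xi,\xi)\lesssim\tau^2|e|^2 .
\]
If we replace $(\tau,e')$ by $(0,e)$, the left side becomes $D^2g[(0,e),\dot k]$. The first two terms change by $O(\tau|e|^2+\tau|e||\dot k|)$, and the third decreases by at least $\tau|\dot k|^2/C$. This proves (2).

\emph{Case II: there is a second minimizing velocity $p+\eta$, with $\eta=r\omega$.} The hypothesis is invariant under reversal, so it suffices to prove the statement for $R\gamma'=(y,q)$. Thus we use the chart $(y,q)$ for $\gamma$, and the cut direction $\bar\omega$ given by the reversed second geodesic. Set
\[
g(\gamma,k)=r^{-2}G(\gamma,rk),\qquad k_0=\omega,\qquad \ell(e)=\dot S(P\bar P^{-1}e,\omega).
\]
By \eqref{E:mid}, $P\bar P^{-1}\bar\omega$ is, up to $O(r)$, a positive multiple of $\omega$ of size $\approx1$. So $\ell(\bar\omega)\gtrsim1$.

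Consider the line $x(t)=\exp_y(q+te)$ and put $\zeta=P\bar P^{-1}e$. By \eqref{E:mid}, $\dot x=S\zeta$. The first variation formula gives
\begin{equation}\label{E:first}
g_\gamma(0,e)=-r^{-2}\,\eta\cdot\dot x=-r^{-1}S(\zeta,\omega).
\end{equation}
Since $|p+\eta|=|p|$, we have $p\cdot\omega=-r/2$. For $e=q$ we have $\dot x=-p$, so $g_\gamma(0,q)=-\frac12$. Together with \eqref{E:Gb}, this proves (1).

Next, let $\ddot x$ be the covariant acceleration of $x(t)$. We claim that
\[
\eta\cdot\ddot x=\p_pE(p;\dot x,\zeta)[\eta]\qquad\text{for all }\eta .
\]
Suppose first that $(y,q)\in I$. For $y'=\exp_xp'$ near $y$, the second $t$-derivative of $c(x(t),y')$ is $-A(p')(\dot x,\dot x)-p'\cdot\ddot x$. Its derivative in $y'$ vanishes at $y$, because $\n_yc(x(t),y)=-q-te$. This is the claim, and it extends to $\cl I$ by continuity.

Now $G$ is the difference of the values of $F$ at two midpoints, both of which are critical. If $k=\omega+t\dot k$, we obtain
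\[
r^2D^2g\big[(0,e),\dot k\big]=E(p+\eta;\dot x,\zeta+b)-E(p;\dot x,\zeta)-\eta\cdot\ddot x=Q(\zeta,b),
\]
where $b=r\dot k+O(r|\zeta|)$ by \eqref{E:mid}. As $\dot k$ varies, $b$ takes every value. Under the hypotheses of (2), $\dot S(\zeta,\omega)=0$ and, by \eqref{E:first}, $|S(\zeta,\omega)|\lesssim r\tau|\zeta|$. Hence $|S_\tau(\zeta,\omega)|\lesssim\tau(r+\tau)|\zeta|$. Lemma~\ref{L:var} applies with $\delta\lesssim\tau|\zeta|$ and gives (2).
\end{proof}

The second application compares $u$ with a slightly shortened supporting function.

\begin{lemma}\label{L:mount}
Let $u$ be a classical solution and $\sigma>0$ be small. Suppose that a function $D$ is twice differentiable at $x$, and is touched from above at $x$ by $u+c(\cdot,z)/(1-\sigma)+{\rm const}$. Let $p=\n u(x)$, and let $(1-\sigma)(p+\eta)$ be a minimizing velocity from $x$ to $z$. Then $\n D(x)=-\eta$. If moreover $|p\cdot\eta|\gtrsim|\eta|^2>0$, then
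\[
\cL D(x)\lesssim1+\sigma H+\frac{W^{-1}(\eta,\eta)}{\sigma|\eta|^2}.
\]
\end{lemma}

\begin{proof}
Write $\eta=r\omega$. By \eqref{E:F} we have $\n D=-\eta$ and, for all $\xi,\zeta_2$,
\[
\n^2D(\xi,\xi)\le\n^2u(\xi,\xi)+E_\sigma(p+\eta;\xi,\zeta_2)\le\n^2u(\xi,\xi)+E(p+\eta;\xi,\zeta_2)+C\sigma|\zeta_2|^2 .
\]
Taking $\xi=S\zeta$ and $\zeta_2=\zeta+b$, this becomes
\begin{equation}\label{E:m1}
\big(\n^2D-A'[\n D]\big)(\xi,\xi)\le W(\xi,\xi)+Q(\zeta,b)+C\sigma(|\zeta|^2+|b|^2).
\end{equation}
Since $|p\cdot\omega|\gtrsim r$, Lemma~\ref{L:var} applies with $r\delta\lesssim|\xi\cdot\omega|+\tau|\zeta|$. So for $2\sigma\le\tau\le\tau_0$ there is $b$ with
\begin{equation}\label{E:m2}
Q(\zeta,b)+c_1\tau|b|^2\lesssim\tau|\zeta|^2+(\xi\cdot\omega)^2/\tau .
\end{equation}
Take $\tau=C_1\sigma$ with $C_1$ large, and sum \eqref{E:m1} over a $W$-orthonormal basis of vectors $\xi$. By \eqref{E:ids}, the first term in Lemma~\ref{L:op}(1) has the required bound.

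It remains to bound $-\tr(S^{-1}S'[\eta])$. Let $\zeta$ be a unit eigenvector of $S$ with eigenvalue $s$, and put $\tau=s+C_1\sigma$. We claim that $-S'[\eta](\zeta,\zeta)\lesssim\tau$. This is trivial if $\tau>\tau_0$. Otherwise, use $|\xi|=s$ and $S(p+\eta)\ge-C\sigma$ in the definition of $Q$ to get
\[
Q(\zeta,b)\ge-S'[\eta](\zeta,\zeta)-Cs-2s|b|-C\sigma(1+|b|^2).
\]
The claim then follows from \eqref{E:m2}. Dividing by $s$ and summing, $-\tr(S^{-1}S'[\eta])\lesssim1+\sigma H$.
\end{proof}

\section{Stay-away property on MTW manifolds}\label{S:main}

\begin{theorem}[\bf Stay-away from cut-locus]\label{T:stay}
Let $M$ be a compact connected Riemannian manifold satisfying (MTW), and let $\rho,\bar\rho$ satisfy Assumption~\ref{A:dens}. Then the potentials $u,\bar u$ are $C^1$, and there is $C$, depending only on $M,\lambda,L$, such that
\[
\dist\big(\p^cu(x),\Cut(x)\big)\ge1/C\qquad\forall\,x\in M .
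\]
\end{theorem}

\begin{corollary}[\bf Regularity of optimal maps]\label{C:reg}
In the setting of Theorem~\ref{T:stay}, the optimal map is a $C^{1,\alpha}$ diffeomorphism for every $\alpha<1$. It is a smooth diffeomorphism if the densities are smooth. Consequently, a compact connected manifold satisfies (MTW) if and only if all optimal maps between smooth positive densities on it are smooth.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{T:LTW} to $u$ and to $\bar u$. The necessity of (MTW) is due to Loeper \cite{L1}; see \cite[Chapter 12]{V}.
\end{proof}

\begin{theorem}[\bf Failure for bounded densities]\label{T:fail}
For every $n\ge2$ there are metrics on $\Sp^n$, arbitrarily $C^\infty$-close to the round metric and satisfying (MTW), with the following property. For some density bounded away from zero and infinity, the continuous optimal map to the uniform measure sends a point $x_0$ to a point of $\Cut(x_0)$ conjugate to $x_0$.
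\end{theorem}

\begin{remark}
Approximating by smooth densities and using Lemma~\ref{L:hol}, we see that $u\in C^1$ for all densities bounded away from zero and infinity, a fact implicit in \cite{O2}. So $x$ and $T(x)$ are always joined by a unique minimizing geodesic. On a product of round spheres this already excludes the cut-locus, which explains why bounded densities suffice in \cite{FKM}.
\end{remark}

\begin{proof}[Sketch of the proof of Theorem~\ref{T:stay}]
By the continuity method it suffices to bound from below, for classical solutions,
\[
d(x):=\dist\big(\gamma(x),\,TM\setminus I\big).
\]
On the sphere, Delano\"e and Loeper \cite{DL} do this by applying the maximum principle to $|\n u|^2$. In general $\p I$ is not smooth, and its fibers are only weakly convex.

We first show that $d$ is a supersolution of $\cL$ up to error terms, in analogy with Oka's lemma on pseudoconvex domains. The large coefficients of $\cL$ lie nearly along the fibers over $x$ and over $T(x)$, and $I$ is convex along both. Lemma~\ref{L:supp} controls the deviation from the fibers in all directions but one. The remaining direction produces an error $\mu/d$, where $\mu$ is the size of $U$ in the cut direction.

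This error is large only when the nearby boundary point is not close to conjugate in that direction. In that case a second geodesic nearly achieves equality in \eqref{E:gap}. Since the gap in \eqref{E:gap} is nonnegative, a convex function of it is a bounded and strongly subharmonic function. This gives a Hardy inequality with a small constant, which absorbs all the errors. It follows that $d^{-m}$ is integrable for every $m$, and the H\"older estimate turns this into a pointwise bound.
\end{proof}

\section{Proof of Theorem \ref{T:stay} (Stay-away from cut-locus)}\label{S:proof}

Until Section~\ref{SS:cont}, $u$ is a classical solution and Assumption~\ref{A:dens} holds. The function $d$ is positive and semiconcave, and $\|d\|_{C^\beta}\lesssim1$. We work where $d<\e_0$, with $\e_0$ small. By Lemma~\ref{L:hol}, Lemma~\ref{L:supp} then applies at every point of $\p I$ nearest to $\gamma(x)$, and at its reversal.

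Fix $c_0>0$ so small that, in Lemma~\ref{L:supp}, $\ell(e)\gtrsim1$ whenever $|e-\omega|\le2c_0$. Define
\[
\mu(x)=\sup_{\gamma',\,\omega}\ \min\big\{U(e,e):\ |e|=1,\ |e-\omega|\le c_0\big\}.
\]
The supremum is over the points $\gamma'\in\p I$ nearest to $\gamma(x)$ and the cut directions $\omega$ at $\gamma'$, parallel transported to $x$. This function is upper semicontinuous, and $\mu H\ge1$. Define $\bar\mu$ symmetrically, and put
\begin{equation}\label{E:V}
V=H+\frac{\mu+\bar\mu}{d^2}\ \ge\ \frac1d .
\end{equation}

\subsection{The distance to the cut-locus is almost a supersolution}

\begin{proposition}\label{P:super}
In the sense of distributions on $\{d<\e_0\}$,
\[
\cL d\le C\Big(dV+\frac{|\n d|_W^2}d\Big).
\]
\end{proposition}

\begin{proof}
By semiconcavity it is enough to consider a point $x$ at which $d$ is twice differentiable. Let $\gamma=\gamma(x)$, let $\gamma'=(x',p')\in\p I$ be a nearest point, and let $\nu$ be the differential of $\dist(\cdot,\gamma')$ at $\gamma$. Then $\nu$ restricts to the differential of $d$ on the graph of $\n u$. So we may choose a smooth $\Phi$ on $TM$ with $d\Phi(\gamma)=\nu$ such that $\Phi\circ\gamma$ has the same $2$-jet as $d$ at $x$. By Lemma~\ref{L:op}(2), \eqref{E:V} and symmetry, it suffices to find a $U$-orthonormal basis for which
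\begin{equation}\label{E:goal}
\sum D^2\Phi(Z_i,Z_i)\lesssim1+dH+\frac\mu d+\frac1d\sum\nu(Z_i)^2 .
\end{equation}

\emph{Step 1: moving the nearest point.} Work in a canonical chart. Let $Z$ be tangent to the graph, and suppose that a curve $\gamma'+tZ'+t^2X$ stays outside $I$ for small $t$, with $Z'$ tangent to the sphere of radius $d$ about $\gamma$. Along a curve in the graph with velocity $Z$, the function $d$ is at most the distance between the two curves, with equality to first order. Locally, that distance is $|\Theta\,(\gamma_1-\gamma_2)|$ for a smooth invertible matrix $\Theta(\gamma_1,\gamma_2)$. Differentiating twice gives
\begin{equation}\label{E:move}
D^2\Phi(Z,Z)\lesssim\frac{|Z-Z'|^2}d+d|Z|^2+|X| .
\end{equation}
Take $\omega,\ell,g$ from Lemma~\ref{L:supp}, and let $Y=(0,p')$. Since $g(\cdot,k_0)\ge0$ on the ball of radius $d$ about $\gamma$, the tangent space of the sphere at $\gamma'$ is $\ker g_\gamma$. In particular
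\begin{equation}\label{E:normal}
|g_\gamma Z|\lesssim|\nu(Z)|+d|Z| .
\end{equation}

\emph{Step 2: choice of the basis.} There is a unit vector $e_*$ with $\ell(e_*)\gtrsim1$ and $U(e_*,e_*)\le\mu$. Let $e_0$ be the $U$-unit vector parallel to $U^{-1}\ell$. Let $e_1,\dots,e_{n-1}$ be a $U$-orthonormal basis of $\ker\ell$ which is also orthogonal for the metric. Since $\ell(e_*)^2\le\mu\,U^{-1}(\ell,\ell)$, we have $|Ue_0|\lesssim\sqrt\mu$. For $i\ge1$ we have $|U(e_i,e)|\le|e|/|e_i|$ for $e\in\ker\ell$, and $|U(e_i,e_*)|\le\sqrt\mu$. Hence
\begin{equation}\label{E:tilt}
|Ue_0|\lesssim\sqrt\mu,\qquad |Ue_i|\lesssim|e_i|^{-1}+\sqrt\mu\quad(i\ge1).
\end{equation}

\emph{Step 3: the direction $e_0$.} Choose $a$ so that $Z'=(0,e_0)+aY$ lies in $\ker g_\gamma$. By \eqref{E:Z} and \eqref{E:normal},
\[
|Z_0-Z'|\lesssim\sqrt\mu+|\nu(Z_0)|+d|e_0| .
\]
The fiber $I(x')$ is open and convex, and $g(\cdot,k_0)\ge0$ on it. So it lies strictly on one side of the hyperplane $\gamma'+\ker g_\gamma$, and the line $\gamma'+tZ'$ misses $I$. By \eqref{E:move},
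\[
D^2\Phi(Z_0,Z_0)\lesssim\frac\mu d+\frac{\nu(Z_0)^2}d+d|e_0|^2 .
\]

\emph{Step 4: the directions $e=e_i$, $i\ge1$.} Now choose $a$ so that $Z'=Z_i+aY$ lies in $\ker g_\gamma$. Then $|a|\lesssim|\nu(Z_i)|+d|e|$. Put
\[
h=|Ue|+|\nu(Z_i)|+d|e|,\qquad \tau=h/|e| .
\]
We have $|Z'-(0,e)|\lesssim h\lesssim|e|$, so $|g_\gamma(0,e)|\lesssim\tau|e|$. If $\tau\le\tau_0$, Lemma~\ref{L:supp} provides $\dot k$ with
\[
D^2g[Z',\dot k]\le C\tau|e|^2-c_2\tau|\dot k|^2+Ch(|e|+|\dot k|)\lesssim h|e| .
\]
If $\tau>\tau_0$, the same final bound holds with $\dot k=0$. Take $X=C_2h|e|\,Y$ with $C_2$ large. Since $g_k=0$ at $(\gamma',k_0)$, we get $g(\gamma'+tZ'+t^2X,\,k_0+t\dot k)<0$ for small $t\ne0$. So this curve stays outside $I$. By \eqref{E:move}, \eqref{E:tilt} and Young's inequality,
\[
D^2\Phi(Z_i,Z_i)\lesssim\frac{a^2}d+d|e|^2+h|e|\lesssim1+\frac\mu d+\frac{\nu(Z_i)^2}d+d|e_i|^2 .
\]
Summing over $i$ gives \eqref{E:goal}.
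\end{proof}

\subsection{A Hardy inequality near the cut-locus}

In this subsection $\e$ is small, and $\psi$ is a Lipschitz function supported in $\{\e\le d\le4\e\}$.

\begin{lemma}\label{L:H}
$\displaystyle\int\psi^2H\lesssim\e^\beta\int|\n\psi|_W^2+\e^{-1/2}\int\psi^2$.
\end{lemma}

\begin{proof}
Mollifying $\n u$ at scale $\sqrt\e$ gives a vector field $X$ with $|\n u-X|\lesssim\e^{\beta/2}$ and $|\n X|\lesssim\e^{-1/2}$. Thus
\[
\tr U^{-1}=\rho^{-1}\dv\big(\rho(\n u-X)\big)+O(\e^{-1/2}).
\]
Multiply by $\psi^2$ and integrate by parts. Since $W\le\tr U^{-1}$, the resulting term is at most
\[
C\e^{\beta/2}\int|\psi|\,|\n\psi|_W\,(\tr U^{-1})^{1/2},
\]
and Young's inequality bounds $\int\psi^2\tr U^{-1}$. The same argument applies to $\bar U$.
\end{proof}

The next lemma is where the global inequality \eqref{E:gap} enters.

\begin{lemma}\label{L:mu}
$\displaystyle\int\psi^2\frac\mu{\e^2}\lesssim\e^\beta\int|\n\psi|_W^2+\log\frac1\e\int\psi^2H$.
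\end{lemma}

\begin{proof}
We fix, in this order, a small constant $\kappa$ and large constants $N_1,N_2$. Put $\sigma=N_1\e$.

\emph{Step 1: reduction.} Let $x$ be in the support of $\psi$, and let $(\gamma',\omega)$ attain the supremum defining $\mu(x)$. Suppose that $\omega$ is a kernel direction, or comes from a second geodesic $\gamma''$ with $\dist(\gamma',\gamma'')^2\le4N_2\e$. Then $U\le S$ and \eqref{E:Sr} give $\mu\lesssim\e$, so $\mu/\e^2\lesssim1/\mu\le H$.

For each remaining point there is a dyadic number $r$ with
\begin{equation}\label{E:r}
r\le\dist(\gamma',\gamma'')<2r,\qquad N_2\e\le r^2\lesssim\e^\beta ;
\end{equation}
the upper bound is Lemma~\ref{L:hol}. There are $O(\log\frac1\e)$ such numbers. So it suffices to fix $r$, call $B_r$ the corresponding set of points, and prove
\begin{equation}\label{E:Br}
\int_{B_r}\psi^2\frac\mu{\e^2}\lesssim r^2\int|\n\psi|_W^2+\int\psi^2H .
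\end{equation}

\emph{Step 2: shortened gaps.} For $\theta=(y,q)$ in a fixed compact neighborhood of $\cl I$, let
\[
D_\theta(x)=u(x)+\bar u(y)+\frac\sigma2|q|^2+\frac{c(x,z)}{1-\sigma},\qquad z=\exp_y(\sigma q).
\]
Let $(1-\sigma)p_*$ be a minimizing velocity from $x$ to $z$. Follow it for time $1-\sigma$, then go to $y$ in time $\sigma$, and let $j$ be the jump of the velocity at $z$. The function $c(x,\cdot)/(1-\sigma)+c(\cdot,y)/\sigma$ is at least $c(x,y)$, is semiconcave with constant $C/\sigma$, and has a supergradient of length $|j|$ at $z$. By \eqref{E:gap},
\begin{equation}\label{E:conf}
D_\theta(x)\gtrsim\sigma|j|^2\gtrsim\sigma\dist\big((x,p_*),R\theta\big)^2 .
\end{equation}

Conversely, let $x\in B_r$. Write $R\gamma(x)=(y,q)$, and let $k$ be the difference of the velocities of $R\gamma''$ and $R\gamma'$, moved to $y$ in a chart. Take $\theta=(y,q+k)$, so that $\dist(R\theta,\gamma'')\lesssim\e$. Continuing the geodesic $\theta$ up to time $1/2$ before turning towards $x$, and using \eqref{E:Gb} and $G(R\gamma',k)=0$, we get
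\begin{equation}\label{E:small}
D_\theta(x)\le G(R\gamma(x),k)\le C_0\e r^2 .
\end{equation}
Here $C_0$ is independent of $\kappa,N_1,N_2$. Put $h=2C_0\e r^2$.

\emph{Step 3: localization.} Choose a maximal $\kappa r$-separated subset of $\cl I$. Consider all triples $(\gamma_1,\gamma_2,t)$, where $\gamma_1,\gamma_2$ belong to this set, $r/2\le\dist(\gamma_1,\gamma_2)\le3r$, and $t\in\kappa r^2\mathbb Z$. For each triple put
\begin{gather*}
\cK=\big\{\theta=(y,q):\ \dist(R\theta,\gamma_2)\le2\kappa r,\ |\bar u(y)-t|\le\kappa r^2\big\},\\
D=\min_{\theta\in\cK}D_\theta,\qquad w=\frac{(h-D)_+^2}h,\qquad
\chi=\chi_0\Big(\frac{\dist(\gamma(x),\gamma_1)}{\kappa r}\Big)\,\chi_0\Big(\frac{|\bar u(T(x))-t|}{\kappa r^2}\Big).
\end{gather*}
Triples with $\cK$ empty are discarded, and $\chi_0$ is a cutoff equal to $1$ on $[0,1]$ and supported in $[0,2]$. The supports of the functions $\chi$ have bounded overlap. The function $D\ge0$ is semiconcave, so $w$ is semiconvex.

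Let $x\in\Omega:=\{\chi>0,\,w>0\}$ be a point where $D$ is twice differentiable. Let $\theta=(y,q)$ attain the minimum, take $p_*$ as in Step 2, and put $p=\n u(x)$, $\eta=p_*-p$. If $N_1$ is large, \eqref{E:conf} shows that
\begin{equation}\label{E:near}
\dist\big((x,p_*),\gamma_2\big)\le3\kappa r .
\end{equation}
So $|\eta|\approx r$. Since $u(x)=-\bar u(T(x))-|p|^2/2$, for $N_2$ large we also have
\[
\tfrac12\big(|p_*|^2-|p|^2\big)=D(x)+\bar u(T(x))-\bar u(y)+O(\sigma)=O(\kappa r^2).
\]
Therefore $-2p\cdot\eta=|\eta|^2+O(\kappa r^2)\approx r^2$, and Lemma~\ref{L:mount} applies. The constants obtained so far in this step do not depend on $N_1$.

Put $\Gamma=W^{-1}(\eta,\eta)/r^2$ on $\Omega$, and $\Gamma=0$ elsewhere. On $\Omega$,
\[
\cL w=\frac2h|\n D|_W^2-\frac{2(h-D)}h\cL D\ge\frac\Gamma{C_0\e}-C\Big(1+\sigma H+\frac\Gamma\sigma\Big).
\]
We fix $N_1$ so large that the last term is absorbed by the first. Since $\Gamma\ge U(\eta,\eta)/r^2\gtrsim1/H$ on $\Omega$, we have there
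\begin{equation}\label{E:one}
1\lesssim\sqrt{\Gamma H}\le\delta\,\Gamma/\e+\e H/\delta\qquad\text{for every }\delta>0 .
\end{equation}
Hence, in the sense of distributions on $\{\chi>0\}$,
\begin{equation}\label{E:sub}
\cL w\ge\frac\Gamma{4C_0\e}-C\e H .
\end{equation}

\emph{Step 4: integration.} On $\{\chi>0\}$ the gradient $\n w$ vanishes a.e.\ outside $\Omega$, and on $\Omega$ it is $\eta$ times a factor in $[0,2]$. So $|\n w|_W\le2r\sqrt\Gamma$. The first factor of $\chi$ has $W$-gradient $O(\sqrt H/r)$, by Lemma~\ref{L:op}(2). For the second factor, \eqref{E:ids} gives
\[
|\langle\n(\bar u\circ T),\n w\rangle_W|\le2|p\cdot\eta|\lesssim r^2 .
\]
With \eqref{E:one}, we obtain $|\langle\n\chi,\n w\rangle_W|\lesssim\sqrt{\Gamma H}$. Testing \eqref{E:sub} with $\psi^2\chi^2$ gives
\[
\int\psi^2\chi^2\frac\Gamma\e\lesssim\int|\psi|\chi^2\,r\sqrt\Gamma\,|\n\psi|_W+\int\psi^2\chi\sqrt{\Gamma H}+\e\int\psi^2\chi^2H .
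\]
By Young's inequality,
\begin{equation}\label{E:cell}
\int\psi^2\chi^2\frac\Gamma{\e^2}\lesssim\int_{\{\chi>0\}}\big(r^2|\n\psi|_W^2+\psi^2H\big).
\end{equation}

Finally, let $x\in B_r$. Choose a triple with $\gamma_1$ within $\kappa r$ of $\gamma(x)$, with $\gamma_2$ within $\kappa r$ of $\gamma''$, and with $t$ within $\kappa r^2$ of $\bar u(T(x))$. Then $\chi(x)=1$. The element $\theta$ in \eqref{E:small} belongs to $\cK$, so $w(x)>0$. By \eqref{E:near}, $\eta/|\eta|$ is within $O(\kappa)\le c_0$ of $\omega$. Hence, for a.e.\ such $x$,
\[
\mu(x)\le U(\eta,\eta)/|\eta|^2\lesssim\Gamma(x).
\]
Summing \eqref{E:cell} over all triples proves \eqref{E:Br}.
\end{proof}

\begin{proposition}[\bf Hardy inequality]\label{P:hardy}
If $\e$ is small, then $\displaystyle\int\psi^2V\lesssim\e^{\beta/2}\int|\n\psi|_W^2$.
\end{proposition}

\begin{proof}
Combine Lemma~\ref{L:mu}, its analogue for $\bar\mu$, and Lemma~\ref{L:H}. Since $1\le4\e V$ on the support of $\psi$ by \eqref{E:V}, we get
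\[
\int\psi^2V\lesssim\log\frac1\e\,\Big(\e^\beta\int|\n\psi|_W^2+\e^{1/2}\int\psi^2V\Big).
\]
The last term is absorbed by the left side.
\end{proof}

\subsection{The a priori estimate}

\begin{proposition}\label{P:apriori}
Every classical solution satisfying Assumption~\ref{A:dens} has $d\gtrsim1$.
\end{proposition}

\begin{proof}
Fix $m>n/\beta$ with $m+1\ge2C$, where $C$ is the constant in Proposition~\ref{P:super}. Let $\e_1$ be small. Let $\chi=\chi(d)$ be a nonincreasing cutoff, equal to $1$ for $d\le\e_1$ and to $0$ for $d\ge2\e_1$, and put $\psi=\chi d^{-m/2}$.

Test Proposition~\ref{P:super} with $\chi^2d^{-m-1}$. The term containing $\chi'$ has a favorable sign, and we obtain
\[
\int\psi^2|\n\log d|_W^2\le\int\psi^2V .
\]
Next take a dyadic partition $\sum\chi_j(d)^2=1$, with $\chi_j$ supported in $[2^{-j},2^{-j+2}]$ and $|\chi_j'|\lesssim2^j$. Applying Proposition~\ref{P:hardy} to each $\chi_j\psi$ gives
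\[
\int\psi^2V\lesssim\e_1^{\beta/2}\Big(m^2\int\psi^2|\n\log d|_W^2+\int d^{-m}|\n\chi|_W^2\Big).
\]
Fix $\e_1$ so small that the first term on the right is absorbed. By Lemma~\ref{L:op}(2), the second is at most $C\int H$. This is bounded, because $\tr U^{-1}=\Delta u+O(1)$ and the same holds for $\bar U$. Hence $\int\psi^2V\lesssim1$, and $\int d^{-m}\lesssim1$ by \eqref{E:V}.

Let $d_0=\min d$. By H\"older continuity, $d\le2d_0$ on a ball of radius $\gtrsim d_0^{1/\beta}$. So $d_0^{\,n/\beta-m}\lesssim1$, which proves the claim.
\end{proof}

\subsection{Final argument}\label{SS:cont}

Consider a sequence of classical solutions whose densities satisfy Assumption~\ref{A:dens} with fixed $\lambda,L$ and converge uniformly. By Lemma~\ref{L:hol}, after normalization and extraction, the potentials and their duals converge in $C^1$. The limits are potentials for the limiting densities. By Proposition~\ref{P:apriori}, the graph of the limiting gradient lies in a compact subset of $I$ which depends only on $M,\lambda,L$. Since the limit $u$ is $C^1$, we have $\p^cu(x)=\{\exp_x\n u(x)\}$. So the conclusion of Theorem~\ref{T:stay} holds for the limit.

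Now let $\rho,\bar\rho$ be smooth. Consider the set of $t\in[0,1]$ for which the transport from $\rho$ to $(1-t)\rho+t\bar\rho$ has a classical solution. It contains $0$, with $u=0$. It is open by the implicit function theorem and Schauder theory, since $\rho\cL$ is an isomorphism from $C^{2,\alpha}/\R$ onto the $C^\alpha$ functions of mean zero. It is closed by the previous paragraph and Theorem~\ref{T:LTW}: the limiting potentials are smooth, and $W>0$ follows from $W\ge0$ and the Jacobian equation. So a classical solution exists for $t=1$.

Finally, Lipschitz densities are uniform limits of smooth ones which satisfy Assumption~\ref{A:dens} with $\lambda/2$ and $2L+1$. The first paragraph then completes the proof of Theorem~\ref{T:stay}.\qed

\section{Proof of Theorem \ref{T:fail} (Failure for bounded densities)}\label{S:fail}

The two lemmas of this section do not use (MTW). Constants may depend on the manifold and on the points $x_0,y_0$.

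\subsection{A potential between two obstacles}

Call $\varphi\in C^1(M)$ \emph{admissible} if it is smooth outside one point and the following holds for some $\Lambda\ge1$. At every other point where $\varphi$ is touched from below by a function $-c(\cdot,y)+{\rm const}$, the Jacobian of $\exp\n\varphi$ is at most $\Lambda$ in absolute value.

\begin{lemma}\label{L:sand}
Let $\varphi,\bar\varphi$ be admissible. Suppose that $\varphi(x)+\bar\varphi(y)+c(x,y)\ge0$ on $M\times M$, with equality at $(x_0,y_0)$. Then there is a density bounded away from zero and infinity whose transport to the uniform measure has a potential $u$ with $\p^cu(x_0)=\{y_0\}$.
\end{lemma}

\begin{proof}
Integrate with respect to the normalized volume, and put $\lambda=1/(2\Lambda)$. Minimize
\[
\mathcal F(w)=\lambda\int w+\int w^c
\]
over continuous $w\le\varphi$. Replacing $w$ by $w^{cc}$, and then raising it until it touches $\varphi$, does not increase $\mathcal F$. So by compactness there is a $c$-convex minimizer $u$.

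Let $\pi$ be the image of the uniform measure under $\exp\n u^c$. The derivative of $\mathcal F$ at $u$ in a continuous direction $\psi$ is $\lambda\int\psi-\int\psi\,d\pi$. Hence $\pi\ge\lambda\vol$, with equality on $\{u<\varphi\}$. On $\{u=\varphi\}$ we have $\p^cu=\{\exp\n\varphi\}$, so $\pi\le\Lambda\vol$ there by the area formula. Thus $\pi$ has a density in $[\lambda,\Lambda]$, and $u$ is its potential.

We claim that $u\ge\tilde u:=\bar\varphi^c$. Note that $\tilde u\le\varphi$. Put $\psi=(\tilde u-u)_+$ and $\Omega=\{\tilde u^c=\bar\varphi\}$. The map $\tilde T=\exp\n\bar\varphi$ sends $\Omega$ onto $M$, with Jacobian at most $\Lambda$. On $\Omega$ we have $(\tilde u-\psi)^c\ge\tilde u^c+\psi\circ\tilde T$. Therefore
\[
\int\min(u,\tilde u)^c\ge\int\tilde u^c+\frac1\Lambda\int\psi .
\]
Since $\max(u,\tilde u)^c+\min(u,\tilde u)^c\le u^c+\tilde u^c$, it follows that $\mathcal F(\max(u,\tilde u))\le\mathcal F(u)-\lambda\int\psi$. So $\psi=0$, as claimed.

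Thus $-c(\cdot,y_0)-\bar\varphi(y_0)\le u\le\varphi$, with equality at $x_0$. As $\varphi$ is $C^1$, this gives $\p^cu(x_0)=\{y_0\}$.
\end{proof}

\subsection{Obstacles at a nondegenerate conjugate point}

\begin{lemma}\label{L:obst}
Let $y_0=\exp_{x_0}p_0$, where $p_0$ is minimizing and conjugate, and let $z_0$ be the midpoint. Suppose that
\begin{equation}\label{E:quart}
f(z):=2c(x_0,z)+2c(z,y_0)-c(x_0,y_0)\gtrsim\dist(z,z_0)^4\qquad\forall\,z\in M .
\end{equation}
Then there are admissible $\varphi,\bar\varphi$ as in Lemma~\ref{L:sand}.
\end{lemma}

\begin{proof}
Write $R(x_0,p_0)=(y_0,q_0)$, and use normal coordinates $a,b,h$ at $x_0,y_0,z_0$. Split $a=a_1+a_2$ with $a_1\in\ker S$ and $a_2\perp\ker S$. Split $b$ in the same way using $\bar S$, and $h$ using $\n^2f(z_0)$. The maps $P$ and $\bar P$ identify these three kernels. Let $k$ be their dimension.

Since $f\ge0$, its cubic Taylor term vanishes on the kernel. So $f\ge|h_2|^2/C-C|h_1|^4$ near $z_0$. Averaging with \eqref{E:quart} gives $f\gtrsim|h_1|^4+|h_2|^2$. Next,
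\begin{align*}
2c(x,z)+2c(z,y)={}&c(x_0,y_0)+f(z)-p_0\cdot a-q_0\cdot b-Ph\cdot a-\bar Ph\cdot b\\
&+O\big((|a|+|b|)(|a|+|b|+|h|^2)\big),
\end{align*}
and $|Ph\cdot a|\lesssim|h_1||a_1|+|h_2||a|$. For $(x,y)$ near $(x_0,y_0)$, the minimizing $z$ is near $z_0$. By Young's inequality,
\[
c(x,y)\ge c(x_0,y_0)-p_0\cdot a-q_0\cdot b-C\big(N(a)+N(b)\big),\qquad N(a):=\big(|a_1|^4+|a_2|^6\big)^{1/3}.
\]
Extend $N(a)$ to a function which is smooth and positive on $M\setminus\{x_0\}$, and extend $p_0\cdot a$ smoothly. Do the same at $y_0$. For $C_3$ large, the $C^1$ functions
\[
\varphi=p_0\cdot a+C_3N(a),\qquad \bar\varphi=-c(x_0,y_0)+q_0\cdot b+C_3N(b)
\]
satisfy the required inequality on all of $M\times M$.

It remains to bound the Jacobian of $\exp\n\varphi$ at a touching point $x$ near $x_0$. There $\n\varphi\in I$ by \cite[Proposition 2.5]{CMS}, and $W=\n^2\varphi-A\ge0$. The Jacobian is comparable to $\det S\det W$. Put $t=N(a)^{1/4}$. By homogeneity,
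\[
|a|\lesssim t^2,\quad|\p_1N|\lesssim t,\quad|\p_2N|\lesssim t^2,\quad|\p^2_{11}N|\lesssim t^{-2},\quad|\p^2_{22}N|\lesssim1 .
\]
Since $W\le\n^2\varphi+K$, Hadamard's inequality gives $\det W\lesssim t^{-2k}$.

For $e,e'\in\ker S(x_0,p_0)$, the derivative $S'[e'](e,e)$ at $(x_0,p_0)$ is a third derivative of $f$ along the kernel, so it vanishes. Hence $S(x,\n\varphi)(e,e)\lesssim t^2|e|^2$, and Hadamard's inequality gives $\det S\lesssim t^{2k}$. So $\varphi$ is admissible, and by symmetry so is $\bar\varphi$.
\end{proof}

\subsection{The example}

Write points of $\Sp^n$ as $(\theta,v)$, with latitude $\theta$ and $v\in\Sp^{n-1}$. For small $\e>0$ consider
\[
ds^2=(1-\e\cos^2\theta)^2\,d\theta^2+\cos^2\theta\,|dv|^2 .
\]
This is the round metric minus $\e(2-\e\cos^2\theta)(d\sin\theta)^2$. So it is smooth and $C^\infty$-close to the round metric, and it satisfies (MTW) by \cite{FR,FRV2}.

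Let $x_0,y_0$ be the endpoints of an arc of the equator of length $l=\pi(1-\e)$. The curvature of the planes spanned by the arc and $\p_\theta$ is $(1-\e)^{-2}$. So the two points are conjugate along the arc.

Take any path from $x_0$ to $y_0$. Let $\theta_1$ be the maximum of $|\theta|$ on it, let $\nu=\cos\theta_1$, and let $l'\ge l$ be the length of its $v$-component (the term $\nu(l'-l)$ below is absent if $\nu=0$). By the Cauchy--Schwarz inequality,
\[
ds\ge\nu|dv|+(1-\e\cos^2\theta)\sqrt{1-\nu^2/\cos^2\theta}\;|d\theta| .
\]
Hence the length of the path is at least
\[
\nu l'+\pi(1-\nu)-\frac{\pi\e}2(1-\nu^2)=l+\nu(l'-l)+\frac{\pi\e}2(1-\nu)^2 .
\]
In particular the arc is minimizing. Let $d_1=\dist(x_0,z)$ and $d_2=\dist(z,y_0)$, and let $\delta$ be the distance from $z$ to the arc. Since $l<\pi$, the excess $l'-l$ controls the squared distance of $v$ from the arc, while $(1-\nu)^2\gtrsim\theta_1^4$. So $d_1+d_2-l\gtrsim\delta^4$. Finally,
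\[
f(z)=\tfrac12\big((d_1+d_2)^2-l^2\big)+\tfrac12(d_1-d_2)^2,\qquad\dist(z,z_0)\lesssim\delta+|d_1-d_2| ,
\]
which proves \eqref{E:quart}.

Lemmas~\ref{L:sand} and~\ref{L:obst} now give a density bounded away from zero and infinity with $\p^cu(x_0)=\{y_0\}$. The graph of the continuous optimal map given by Theorem~\ref{T:O2} lies in the closed set $\p^cu$. So $T(x_0)=y_0$, and Theorem~\ref{T:fail} is proved.\qed

\end{document}
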